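\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\coreg}{\operatorname{coreg}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
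\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title[Fano manifolds without large complex structure limits]{Fano manifolds without\\ large complex structure limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 12$ we construct a rigid rational Fano manifold of dimension $n$ on which no family of Calabi--Yau pairs degenerates maximally. More precisely, every such degeneration has coregularity at least $\lfloor n/12\rfloor$. The same number is a lower bound for the coregularity, and for the complexity of torus actions, on all klt Fano limits of the manifold. In addition, its smooth anticanonical divisors form a complete family of Calabi--Yau manifolds with no maximally unipotent monodromy.
\end{abstract}

\maketitle

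\section{Introduction}

Let $X$ be a complex Fano manifold. A Calabi--Yau pair on $X$ is given by an effective $\Q$-divisor $D\sim_{\Q}-K_X$ such that $(X,D)$ is log canonical. Its coregularity is the smallest dimension of a stratum of the divisors of coefficient one on a log resolution. Pairs of coregularity zero are called maximal, the model being a toric variety with its boundary. A given $X$ need not carry a maximal pair, so one allows both $X$ and $D$ to vary and to degenerate. A degeneration of coregularity zero is a \emph{large complex structure limit}. A basic question is whether every Fano manifold has one.

Such a limit is the starting point of the geometric constructions of mirrors, see \cite{Aur,GS,KS}, and its existence is assumed there. The question has two close relatives. One asks whether the anticanonical Calabi--Yau hypersurfaces of $X$ admit a degeneration with maximally unipotent monodromy. The other asks how large a torus can act on a klt Fano variety to which $X$ degenerates.

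In this paper we show that the first two questions have a negative answer, and that the defect in all three can grow linearly with the dimension. For each $n\geq 12$ we construct a rigid rational Fano manifold $X$ of dimension $n$ with very ample anticanonical class. Put $c=\lfloor n/12\rfloor$. We prove three theorems about $X$. First, every degeneration of Calabi--Yau pairs on $X$ has coregularity at least $c$, whatever its special fibre is (Theorem~\ref{thm_pairs}). Second, if a klt Fano variety is a $\Q$-Gorenstein limit of manifolds deformation equivalent to $X$, then its coregularity is at least $c$, and every torus acting on it has complexity at least $c$ (Theorem~\ref{thm_klt}). Third, the smooth anticanonical divisors of $X$ form a complete family in which no monodromy is maximally unipotent (Theorem~\ref{thm_monodromy}).

The reason lies in the relation among the three basic semi-invariants of the tetrahedral group. It defines the orbifold line with cone points of orders $2,3,3$, on which every Calabi--Yau pair is klt. We build a Fano manifold which has a rational contraction onto this orbifold. The canonical bundle formula then shows that the orbifold cannot change in any degeneration of Calabi--Yau pairs, and that all strata dominate it.

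The earlier results on Fano manifolds known to us point in the opposite direction. Avilov, Loginov and Przyjalkowski \cite{ALP} proved that in 100 of the 105 families of Fano threefolds the general member carries a maximal pair. In some of the other families it does not, but this says nothing against maximal pairs on special members or on limits. Toric degenerations, which provide maximal pairs, exist for spherical varieties \cite{AB} and for Fano threefolds with very ample anticanonical class \cite{KKPS}. They are expected whenever $X$ is mirror to a Laurent polynomial \cite{CKPT}. If non-normal limits are allowed, every projective variety degenerates to one with a torus action of complexity one \cite{KMM}. On the negative side, singular Fano varieties without maximal pairs are well known, namely the exceptional ones of Shokurov \cite{Sho}; see the survey \cite{Mor}. Calabi--Yau manifolds with moduli but without maximally unipotent monodromy were found by Rohde \cite{Roh}, by a quotient construction which does not present them as anticanonical divisors of Fano manifolds.

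Several of our tools are borrowed. Threefolds with an almost transitive action of $\PGL_2$ go back to Mukai and Umemura \cite{MU}. Twisting a variety over a Grassmannian is the approximation of a classifying space used in \cite{Tot}. Passing from a Calabi--Yau pair to the base of a fibration is standard in the theory of complements, see e.g.\ \cite{FFMP}. The fact that a large $\alpha$-invariant prevents degenerations, by inversion of adjunction, is used in \cite{Che}. What we add is a smooth Fano variety with an exceptional orbifold as a rational contraction, and the consequences of this for its degenerations.

\subsection{Outline of the paper}
We work over $\C$ and use the terminology of \cite{KM}. Section~\ref{sec_background} recalls coregularity, the canonical bundle formula and the tetrahedral orbifold. In section~\ref{sec_construction} we construct the manifolds, prove that they are Fano and rigid, and describe their contractions. Section~\ref{sec_pairs} contains the main estimate and the first theorem. The second theorem is proved in section~\ref{sec_klt}. The last section treats anticanonical divisors and ends with some examples.

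\section{Background material}\label{sec_background}

\subsection{Forms and coregularity}\label{sub_coreg}
It is convenient to describe Calabi--Yau pairs by pluricanonical forms. Let $V$ be a normal variety, projective over a base which is either a point or a smooth affine curve. A \emph{model} of $V$ is a normal variety, projective over the same base, with a birational map to $V$ over the base.

\begin{notation}
Let $\omega$ be a nonzero rational $r$-canonical form on $V$. For a model $W$ we put
$$\Delta_W=-\tfrac1r\dv_W(\omega),$$
so that $K_W+\Delta_W\sim_{\Q}0$ and all the pairs $(W,\Delta_W)$ are crepant to each other. We say that $\omega$ is \emph{log canonical} if all coefficients of all $\Delta_W$ are at most $1$. Prime divisors of coefficient $1$, on any model, are the \emph{lc places} of $\omega$.

An \emph{snc model} is a smooth model $W$ on which $\Delta_W$ has simple normal crossing support. Its \emph{strata} are $W$ itself and the irreducible components of intersections of lc places lying on $W$.
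\end{notation}

It suffices to check log canonicity on one snc model. If $\omega$ is log canonical, the strata other than $W$ are exactly the centres of lc places on $W$, see \cite[Section~2.3]{KM}.

\begin{defn}
The \emph{coregularity} $\coreg(\omega)$ of a log canonical form is the smallest dimension of a stratum of an snc model.
\end{defn}

This number does not depend on the snc model. Indeed, $\dim V-\coreg(\omega)$ is the largest rational rank of a quasi-monomial valuation of log discrepancy zero, since on every snc model these valuations are the monomial valuations along strata \cite[Section~5]{JM}.

A \emph{Calabi--Yau pair} $(V,\Delta)$ is a log canonical pair with $\Delta\geq0$ and $K_V+\Delta\sim_{\Q}0$. Equivalently, $\Delta=\Delta_V$ for a log canonical form $\omega$ with no divisor of zeroes on $V$. We then write $\coreg(V,\Delta)=\coreg(\omega)$. The coregularity of a klt Fano variety is the minimum over all Calabi--Yau pairs on it.

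\subsection{The canonical bundle formula}
Let $g\colon V\to U$ be a surjective morphism with connected fibres between normal varieties which are projective over a smooth affine curve $C$. Let $\omega$ be a log canonical form on $V$. For a prime divisor $P$ on a model $U'$ of $U$, choose a model $V'$ of $V$ with a morphism $g'\colon V'\to U'$. Let $t_P$ be the largest $t$ such that $(V',\Delta_{V'}+t\,g'^*P)$ is sub-log canonical over the generic point of $P$. The \emph{discriminant} is
$$B_{U'}=\sum_P b_P\,P,\qquad b_P=1-t_P\leq 1 .$$
The number $b_P$ depends only on the valuation of $P$. It equals $1$ if some lc place dominates $P$.

We need the following case of the theorem of Kawamata and Ambro \cite{Kaw,Amb}, in the log canonical form given in \cite[Theorem~3.6]{FG}.

\begin{thm}\label{thm_cbf}
Assume that $\Delta_V$ is effective over the generic point of $U$. Then on every sufficiently high smooth model $U'$ of $U$ the divisor $-(K_{U'}+B_{U'})$ is nef over $C$.
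\end{thm}

In the language of \cite{FG}, the effectivity assumption makes $g$ an lc-trivial fibration. Since $K_V+\Delta_V\sim_{\Q}0$, the divisor $-(K_{U'}+B_{U'})$ is its moduli part.

We also use inversion of adjunction. Let $H$ be a normal Cartier prime divisor on a normal variety $U$, and let $\Theta\geq 0$ be a $\Q$-divisor not containing $H$, with $K_U+H+\Theta$ $\Q$-Cartier. If $(H,\Theta|_H)$ is klt, then $(U,H+\Theta)$ is plt near $H$ \cite[Theorem~5.50]{KM}. If $(H,\Theta|_H)$ is log canonical, then so is $(U,H+\Theta)$ near $H$ \cite{Kwk}.

\subsection{The tetrahedral orbifold}\label{sub_tetra}
Consider Klein's binary forms
$$\sigma_1=xy(x^4-y^4),\qquad \sigma_2,\ \sigma_3=x^4+y^4\pm2i\sqrt3\,x^2y^2,$$
which satisfy
\begin{equation}\label{eq_klein}
\sigma_2^3-\sigma_3^3=12i\sqrt3\,\sigma_1^2 .
\end{equation}
The stabilizer of $[\sigma_2]$ in $\PGL_2$ is the tetrahedral group $\Gamma\simeq A_4$. The quotient map $\PP^1\to\PP^1/\Gamma\simeq\PP^1$ is given by $[\sigma_2^3:\sigma_3^3]$. By \eqref{eq_klein} it has ramification indices $2,3,3$ over three points $p_1,p_2,p_3$.

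\begin{notation}
For $c\geq1$ we put
$$S_c=(\PP^1)^c,\qquad B_c=\sum_{j=1}^c\pr_j^*\big(\tfrac12p_1+\tfrac23p_2+\tfrac23p_3\big).$$
The divisor $-(K_{S_c}+B_c)$ has multidegree $(\frac16,\ldots,\frac16)$.
\end{notation}

The next lemma says that the $\alpha$-invariant of this pair is at least $2$. The argument is the usual one for products, cf.\ \cite{CS}.

\begin{lem}\label{lem_alpha}
If $\Theta$ is an effective $\Q$-divisor on $S_c$ of multidegree $(\theta_1,\ldots,\theta_c)$ with all $\theta_j<\frac13$, then $(S_c,B_c+\Theta)$ is klt.
\end{lem}

\begin{proof}
For $c=1$ all coefficients are less than $1$. Let $c>1$ and let $H\simeq S_{c-1}$ be any fibre of $\pr_1$. Write $B_c+\Theta=aH+\Theta'$, where $\Theta'$ does not contain $H$. Then $a\leq\frac23+\theta_1<1$. The restriction $\Theta'|_H$ is the sum of $B_{c-1}$ and an effective divisor of multidegree $(\theta_2,\ldots,\theta_c)$, so $(H,\Theta'|_H)$ is klt by induction. Hence $(S_c,H+\Theta')$ is plt near $H$, and $(S_c,aH+\Theta')$ is klt near $H$.
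\end{proof}

\section{The manifolds}\label{sec_construction}

\subsection{A Fano manifold of dimension twelve}
Let $V_d=\Sym^d\C^2$. The projectivization of a vector space or of a bundle is its space of lines. The fourth powers form a rational normal curve $R\subset\PP(V_4)$. The ideal of $R$ is generated by six quadrics: the five coefficients of the Hessian and the quadratic invariant $I$. These are the $\mathrm{GL}_2$-equivariant quadratic maps
$$\mathrm{Hess}\colon V_4\to V_4\otimes(\det\C^2)^{2},\qquad I\colon V_4\to(\det\C^2)^{4}.$$
Let $Q=\{I=0\}$, a smooth quadric threefold, and let $\Phi$ be the blow-up of $Q$ along $R$. Thus $\Phi\subset\PP(V_4)\times\PP(V_4)$ is the closure of the graph of the Hessian on $Q$. We have $I(\sigma_2)=0$. The orbit of $[\sigma_2]$ has dimension $3$ and misses $R$, so $\Phi$ contains an open orbit isomorphic to $\PGL_2/\Gamma$.

\begin{constr}\label{constr_M}
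Let $\cS\subset\C^6\otimes\cO$ be the tautological bundle on $\Gr=\Gr(2,6)$. We define $p\colon M\to\Gr$ to be the bundle with fibre $\Phi\times\PP^1$ associated with $\cS$. It is a closed subvariety of
$$\PP(\Sym^4\cS)\times_{\Gr}\PP(\Sym^4\cS)\times_{\Gr}\PP(\cS).$$
We denote by $\xi,\xi',\eta$ the classes of $\cO(1)$ on the three factors, and by $h$ the Pl\"ucker class.
\end{constr}

\begin{prop}\label{prop_fano}
The variety $M$ is a rational projective manifold of dimension $12$, its cohomology consists of classes of type $(k,k)$, and
$$-K_M=\xi+\xi'+2\eta+h$$
is very ample.
\end{prop}

\begin{proof}
The bundle $p$ is Zariski locally trivial. Its base and its fibre are smooth and rational, of dimensions $8$ and $4$, and have only classes of type $(k,k)$. Since the Hodge polynomial is multiplicative in such bundles, the first assertions follow.

We have $c_1(\cS)=-h$, $c_1(\Sym^4\cS)=-10h$ and $-K_{\Gr}=6h$. So the anticanonical class of $\PP(\Sym^4\cS)$ is $5\xi-4h$. The equation $I=0$ defines a divisor of class $2\xi-4h$, which therefore has anticanonical class $3\xi$. Blowing up the bundle of curves $R$ subtracts the exceptional divisor $E$, and the factor $\PP(\cS)$ contributes $2\eta-h$. Hence
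$$-K_M=3\xi-E+2\eta-h .$$
The Hessian is a section of $\Sym^4\cS\otimes\cO(2\xi-2h)$ whose zero scheme is the centre of the blow-up. Thus $\xi'=2\xi-2h-E$, which gives the formula. Finally, $\xi,\xi',\eta,h$ are the hyperplane classes of the closed embedding
$$M\subset\PP(\Sym^4\C^6)\times\PP(\Sym^4\C^6)\times\PP^5\times\Gr ,$$
so $-K_M$ is very ample.
\end{proof}

\subsection{Rigidity}

\begin{prop}\label{prop_rigid}
We have $H^1(M,T_M)=0$.
\end{prop}

\begin{proof}
The higher direct images of $\cO_M$ vanish, so $H^1(M,p^*T_{\Gr})=H^1(\Gr,T_{\Gr})=0$. It remains to show that $H^1(M,T_{M/\Gr})=0$. For $i=0,1$ the sheaf $R^ip_*T_{M/\Gr}$ is the bundle associated with the $\PGL_2$-module $H^i(\Phi\times\PP^1,T)$. This module is $H^0(T_\Phi)\oplus V_2$ for $i=0$ and $H^1(T_\Phi)$ for $i=1$.

For the blow-up $\Phi\to Q$ we have the standard exact sequence
$$0\to H^0(T_\Phi)\to H^0(T_Q)\to H^0(N_{R/Q})\to H^1(T_\Phi)\to H^1(T_Q)=0 .$$
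Here $H^0(T_Q)=\Lambda^2V_4=V_2\oplus V_6$, and
$$H^0(N_{R/Q})\subset H^0(N_{R/\PP^4})=\mathfrak{gl}(V_4)/\mathfrak{gl}_2=V_4\oplus V_6\oplus V_8 .$$
So both modules are sums of representations $V_{2a}$ with $1\leq a\leq4$.

The bundle associated with $V_{2a}$ is $\Sym^{2a}\cS^*\otimes\cO(-ah)$, of highest weight $(a,-a,0,0,0,0)$. Adding $(5,4,3,2,1,0)$ gives $(5+a,\,4-a,\,3,2,1,0)$, which has a repeated entry. By Bott's theorem the bundle has no cohomology. The Leray spectral sequence finishes the proof.
\end{proof}

\subsection{The contraction}

\begin{defn}\label{def_contract}
Let $S$ be a projective manifold and $B=\sum_H(1-\frac1{m_H})H$, where $H$ runs over the prime divisors of $S$ and the $m_H$ are positive integers, almost all equal to $1$. A projective manifold $X$ \emph{contracts onto} $(S,B)$ if there are a normal projective variety $Y$ and a surjective morphism $g\colon Y\to S$ such that
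\begin{enumerate}
\item an open subset $Y^\circ\subset Y$, with complement of codimension at least $2$, is isomorphic to an open subset of $X$,
\item the fibres of $g$ are connected and all have the same dimension,
\item for every $H$, all multiplicities of $g^*H$ are at least $m_H$.
\end{enumerate}
\end{defn}

Condition (1) is the essential one. It says that every prime divisor of $Y$ is also a prime divisor of $X$.

\begin{prop}\label{prop_contract}
The manifold $M$ contracts onto $(S_1,B_1)$.
\end{prop}

\begin{proof}
Let $P=\PP(\Hom(\C^2,\C^6))\simeq\PP^{11}$, and let $P^\circ\subset P$ be the set of injective maps. Its complement has codimension $5$. The map $P^\circ\to\Gr$, $\varphi\mapsto\operatorname{im}\varphi$, is the principal $\PGL_2$-bundle associated with $\cS$. Hence $M$ contains the open subset
$$P^\circ\times^{\PGL_2}\big((\PGL_2/\Gamma)\times\PP^1\big)=(P^\circ\times\PP^1)/\Gamma ,$$
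where $\gamma\in\Gamma$ acts by $(\varphi,z)\mapsto(\varphi\gamma^{-1},\gamma z)$. We put
$$Y=(P\times\PP^1)/\Gamma,\qquad Y^\circ=(P^\circ\times\PP^1)/\Gamma,$$
and let $g\colon Y\to\PP^1/\Gamma$ be the projection. Then (1) holds. Every fibre of $g$ is the image of a copy of $P$, which gives (2). The group $\Gamma$ acts freely on $P^\circ\times\PP^1$, so the quotient map is \'etale over $Y^\circ$. Therefore the fibres of $g$ over $p_1,p_2,p_3$ have multiplicities $2,3,3$.
\end{proof}

\begin{notation}\label{not_X}
From now on $n\geq12$, $c=\lfloor n/12\rfloor$, and
$$X=M^c\times\PP^{\,n-12c},\qquad (S,B)=(S_c,B_c).$$
\end{notation}

Taking products in Propositions~\ref{prop_fano}, \ref{prop_rigid} and~\ref{prop_contract}, and using the K\"unneth formula, we obtain the following.

\begin{cor}\label{cor_X}
The variety $X$ is a rational Fano manifold of dimension $n$ with $-K_X$ very ample and $H^1(X,T_X)=0$. Its cohomology consists of classes of type $(k,k)$. It contracts onto the $c$-dimensional pair $(S,B)$.
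\end{cor}

\section{Degenerations of Calabi--Yau pairs}\label{sec_pairs}

Let $C$ be a smooth affine curve with a point $0$, and let $C^\circ=C\setminus\{0\}$. We write $U=S\times C$ and $U_0=S\times\{0\}$. The contraction gives a dominant rational map $X\times C\dashrightarrow U$ over $C$.

\begin{prop}\label{prop_key}
Let $\omega$ be a log canonical form on $X\times C$ which has no divisor of zeroes on $X\times C^\circ$. Let $\cW$ be an snc model on which the map to $U$ is a morphism. Then every stratum of $\cW$ which meets the fibre over $0$ is mapped onto $U$ or onto $U_0$.
\end{prop}

\begin{proof}
Take $g\colon Y\to S$ as in Definition~\ref{def_contract}. The variety $V=Y\times C$ is a model of $X\times C$. Every prime divisor of $Y\times C^\circ$ is a prime divisor of $X\times C^\circ$, so $\Delta_V$ is effective over $C^\circ$. Thus Theorem~\ref{thm_cbf} applies to $V\to U$.

We first bound the discriminant on $U$ from below. Let $H\neq U_0$ be a prime divisor of $U$, and let $G$ be a component of its preimage in $V$. By equidimensionality $G$ dominates $H$. So $G$ does not lie over $0$, and its coefficient in $\Delta_V$ is non-negative. If $m$ is the multiplicity of $G$ in the pull-back of $H$, then $t_H\leq\frac1m$. Together with Definition~\ref{def_contract}~(3) this gives
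\begin{equation}\label{eq_disc}
B_U=b\,U_0+B\times C+\Theta_1,
\end{equation}
where $b\leq1$ and $\Theta_1$ is effective and does not contain $U_0$.

We claim that $b_P<1$ for every prime divisor $P\neq U_0$ over $U$ whose centre meets $U_0$. Choose a smooth model $\mu\colon U'\to U$ which contains $P$ as a divisor and on which $-(K_{U'}+B_{U'})$ is nef over $C$. Since $U$ is smooth, there is an effective $\mu$-exceptional divisor $F$ such that $-F$ is $\mu$-ample. Let $A$ be the pull-back to $U$ of a divisor of multidegree $(a,\ldots,a)$ on $S$, with $a$ so large that $\mu^*A-F$ is ample over $C$. Fix a rational number $\eps>0$ with $\eps a<\frac16$. The divisor
$$-(K_{U'}+B_{U'})+\eps(\mu^*A-F)$$
is ample over the affine curve $C$. So it is $\Q$-linearly equivalent to an effective divisor $L$ which does not contain the strict transform of $U_0$.

Now $K_{U'}+B_{U'}+L+\eps F\sim_{\Q}\eps\mu^*A$, so this divisor is the pull-back of its push-forward. Putting $\Theta=\Theta_1+\mu_*L$ and using \eqref{eq_disc}, we get
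\begin{equation}\label{eq_pull}
K_{U'}+B_{U'}+L+\eps F=\mu^*(K_U+b\,U_0+B\times C+\Theta)\sim_{\Q}\eps\mu^*A .
\end{equation}
The divisor $\Theta$ is effective and does not contain $U_0$. By \eqref{eq_pull} its restriction to $U_0\simeq S$ has all degrees equal to $\frac16+\eps a<\frac13$. By Lemma~\ref{lem_alpha} the pair $(S,B+\Theta|_{U_0})$ is klt. By inversion of adjunction the pair
$$(U,\ U_0+B\times C+\Theta)$$
is plt near $U_0$, and $U_0$ is its only divisor of coefficient $1$ there. So $P$ has coefficient less than $1$ in the crepant pull-back of this pair. Since $b\leq1$ and $L+\eps F\geq0$, formula \eqref{eq_pull} shows that $b_P$ is at most this coefficient. This proves the claim.

Let $Z\neq\cW$ be a stratum meeting the fibre over $0$. It is the centre of an lc place $E$, and its image in $U$ is the centre of the restriction of $\ord_E$ to $\C(U)$. If this restriction is trivial, the image is $U$. Otherwise, by Abhyankar's inequality and \cite[Lemma~2.45]{KM}, the restriction is a multiple of $\ord_P$ for a prime divisor $P$ over $U$. Then $E$ dominates $P$ on suitable models, so $b_P=1$. The centre of $P$ meets $U_0$, hence $P=U_0$ by the claim.
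\end{proof}

\begin{cor}\label{cor_form}
Every form $\omega$ as in Proposition~\ref{prop_key} has $\coreg(\omega)\geq c$.
\end{cor}

\begin{proof}
A stratum which meets the fibre over $0$ dominates $S$, so its dimension is at least $c$. Any other stratum lies over a point $t\in C^\circ$. For it we apply the proposition to the pointed curve $(C^\circ,t)$.
\end{proof}

We can now state the first main result.

\begin{thm}\label{thm_pairs}
Let $X$ be the Fano manifold of Notation~\ref{not_X}. Let $\cX$ be a normal variety, projective over $C$, which is isomorphic to $X\times C^\circ$ over $C^\circ$. Then every Calabi--Yau pair $(\cX,\Delta)$ satisfies
$$\coreg(\cX,\Delta)\geq\lfloor n/12\rfloor .$$
In particular, $X$ has no large complex structure limit.
\end{thm}

\begin{proof}
The variety $\cX$ is a model of $X\times C$. The form which defines $\Delta$ is log canonical and has no divisor of zeroes on $X\times C^\circ$, so Corollary~\ref{cor_form} applies.
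\end{proof}

\begin{rem}
The special fibre may be reducible or non-reduced, and $\Delta$ may vary arbitrarily with the point of $C$. The triviality of $\cX$ over $C^\circ$ is only a normalization. Since $H^1(X,T_X)=0$, any projective family over a curve with one fibre isomorphic to $X$ takes this form after a finite base change and after shrinking the base.
\end{rem}

\section{Limits with klt singularities}\label{sec_klt}

\begin{defn}
A \emph{klt limit} of $X$ is a klt variety $X_0$ which is the fibre over $0$ of a flat projective family $\cX\to C$ with the following properties: $-K_{\cX}$ is $\Q$-Cartier and ample over $C$, and the fibres over $C^\circ$ are manifolds connected with $X$ by a chain of smooth families of Fano manifolds.
\end{defn}

Every Fano manifold deformation equivalent to $X$ is a klt limit of $X$.

\begin{lem}\label{lem_hilb}
For every klt limit $X_0$ the family can be chosen isomorphic to $X\times C^\circ$ over $C^\circ$.
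\end{lem}

\begin{proof}Choose $m$ such that $-mK$ is Cartier and relatively very ample on $\cX$ and on the finitely many families in the chain. It has no higher cohomology on the fibres. So it embeds all of them in one projective space $\PP^k$, with the same Hilbert polynomial.

In the Hilbert scheme of $\PP^k$, the Fano manifolds embedded by the complete system $|-mK|$ form an open subset. This subset is smooth. Indeed, for such a manifold $H^1(\cO(1))$, $H^2(\cO)$ and $H^2(T)$ vanish by the theorems of Kodaira and Nakano, so $H^1$ of its normal bundle vanishes. The points representing $X$ and the general fibres of $\cX$ lie in one connected component of this subset, which is therefore irreducible. Since $H^1(X,T_X)=H^1(X,\cO_X)=0$, the $\PGL_{k+1}$-orbit of $[X]$ is open in that component. Hence $[X_0]$ lies in the closure of the orbit.

Take a smooth pointed affine curve, again called $C$, with a map to the Hilbert scheme which sends $0$ to $[X_0]$ and $C^\circ$ into the orbit. After a finite base change and shrinking, the map from $C^\circ$ lifts to $\PGL_{k+1}$. The new family $\cX$ is then trivial over $C^\circ$. It is normal, being flat over a smooth curve with normal fibres. The classes $-mK_{\cX}$ and $\cO(1)$ agree on the generic fibre, and all fibres are integral. So these classes differ by a divisor pulled back from $C$, and $-K_{\cX}$ is $\Q$-Cartier and ample over $C$.
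\end{proof}

\begin{prop}\label{prop_subfield}
For every klt limit $X_0$ there is a dominant rational map $\pi\colon X_0\dashrightarrow S$ with the following property. For every Calabi--Yau pair $(X_0,D_0)$ there is an snc model on which $\pi$ is a morphism and all strata dominate $S$. In particular, every lc place of $(X_0,D_0)$ defines the trivial valuation on $\pi^*\C(S)$.
\end{prop}

\begin{proof}
Take $\cX$ as in Lemma~\ref{lem_hilb}. The rational map $\cX\dashrightarrow S$ is defined at the generic point of $X_0$, and we let $\pi$ be its restriction. This does not depend on $D_0$.

For sufficiently divisible $r$ the divisor $rD_0$ belongs to $|-rK_{X_0}|$, the divisor $rK_{\cX}$ is Cartier, and $H^1(X_0,-rK_{X_0})=0$. After shrinking $C$ we can therefore extend $D_0$ to an effective divisor $\cD\sim_{\Q}-K_{\cX}$ with $\cD|_{X_0}=D_0$. By inversion of adjunction, and after shrinking again, $(\cX,X_0+\cD)$ is a Calabi--Yau pair.

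Let $\cW\to\cX$ be a log resolution of this pair on which the map to $U$ is a morphism, and let $W$ be the strict transform of $X_0$. By adjunction, $(W,(\Delta_{\cW}-W)|_W)$ is the crepant pull-back of $(X_0,D_0)$. So $W$ is an snc model of this pair. Its strata, including $W$ itself, are strata of $\cW$ lying over $0$. By Proposition~\ref{prop_key} all of them dominate $S$. Since $X_0$ is klt and Fano, it carries at least one Calabi--Yau pair, so $\pi$ is dominant.

Finally, the centre on $W$ of an lc place is a stratum. A valuation whose centre dominates $S$ is trivial on $\pi^*\C(S)$.
\end{proof}

To pass to torus actions we use \cite[Theorem~A.2]{BLX} in the following form. If a nontrivial test configuration of a klt Fano variety has a klt Fano special fibre, then the induced divisorial valuation is a multiple of $\ord_E$, where $E$ is an lc place of some Calabi--Yau pair on the variety. Recall that the \emph{complexity} of a faithful action of a torus $T$ on $X_0$ is $\dim X_0-\dim T$. It equals the transcendence degree of $\C(X_0)^T$.

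\begin{thm}\label{thm_klt}
Let $X_0$ be a klt limit of the manifold $X$ of Notation~\ref{not_X}. Then
\begin{enumerate}
\item $\coreg(X_0)\geq\lfloor n/12\rfloor$,
\item every faithful torus action on $X_0$ has complexity at least $\lfloor n/12\rfloor$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Proposition~\ref{prop_subfield}.

For (2), let $T$ be a nontrivial torus acting faithfully on $X_0$. Let $f_1,\ldots,f_c$ be the pull-backs under $\pi$ of the coordinates of $S$. They are algebraically independent. Write $f_j=s_j/s_0$ with $s_0,\ldots,s_c\in H^0(X_0,-rK_{X_0})$ for a suitable $r$. Choose a nontrivial one-parameter subgroup $\lambda$ of $T$ which takes distinct values on the finitely many $T$-weights occurring in $s_0,\ldots,s_c$.

For a section $s$ let $\wt(s)$ be the smallest $\lambda$-weight occurring in $s$. The formula $v(s/s')=\wt(s)-\wt(s')$ defines a valuation of $\C(X_0)$. It is the valuation of a product test configuration, whose special fibre is $X_0$. By the result just quoted and Proposition~\ref{prop_subfield}, $v$ is trivial on $\C(f_1,\ldots,f_c)$.

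Let $\bar s_j$ be the part of $s_j$ of smallest $\lambda$-weight. By the choice of $\lambda$ it is an eigenvector of $T$. Since $v(f_j)=0$, the vectors $\bar s_j$ and $\bar s_0$ have the same $\lambda$-weight, hence the same $T$-weight. So the functions $\bar f_j=\bar s_j/\bar s_0$ are $T$-invariant, and $v(f_j-\bar f_j)>0$.

Suppose that $\Psi(\bar f_1,\ldots,\bar f_c)=0$ for a nonzero polynomial $\Psi$. Then $\Psi(f_1,\ldots,f_c)$ is a nonzero element of $\C(f_1,\ldots,f_c)$ on which $v$ is positive, a contradiction. Thus $\C(X_0)^T$ has transcendence degree at least $c$.
\end{proof}

\section{Anticanonical divisors}\label{sec_cy}

\subsection{Monodromy}
Since $-K_X$ is very ample, a general $D\in|-K_X|$ is smooth. By adjunction and the Lefschetz theorem it is a simply connected Calabi--Yau manifold of dimension $d=n-1$.

We recall what we need about limit Hodge structures from \cite{Ste}; their relation to strata is also discussed in \cite[Section~4]{NX}. Let $\cD\to C$ be a projective semistable degeneration of Calabi--Yau manifolds of dimension $d$, with special fibre $\cD_0$. Let $N$ be the logarithm of the monodromy on $H^d$. The top piece $F^d$ of the limit Hodge filtration is the line $H^0(\cD_0,\omega_{\cD_0})$. Let $\Omega$ span it. Then $\Omega$ has type $(d,q)$ in the Deligne splitting, where $q$ is the largest number such that $\Omega$ has a nonzero residue along an intersection of $q+1$ components of $\cD_0$. Since $N$ has type $(-1,-1)$, we have $N^{q+1}\Omega=0$. The monodromy is \emph{maximally unipotent} if $N^d\neq0$. This requires a class of type $(d,d)$, and so it forces $q=d$.

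\begin{thm}\label{thm_monodromy}
Let $X$ be the manifold of Notation~\ref{not_X}.
\begin{enumerate}
\item Every small deformation of a smooth divisor $D\in|-K_X|$ is isomorphic to a member of $|-K_X|$.
\item Consider any algebraic family of smooth members of $|-K_X|$ over $C^\circ$, and let $N$ be the logarithm of the unipotent part of its monodromy at $0$. Then $N^{n-c}\Omega=0$, where $c=\lfloor n/12\rfloor$. Moreover $N^{n-1}=0$, so the monodromy is not maximally unipotent.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary~\ref{cor_X} we have $H^1(X,T_X)=0$ and
$$H^2(X,T_X(-D))=H^2(X,\Omega_X^{n-1})=0 .$$
Hence $H^1(D,T_X|_D)=0$, and the Kodaira--Spencer map $H^0(N_{D/X})\to H^1(T_D)$ is surjective. Its source is the tangent space of $|-K_X|$ at $D$, because $H^1(X,\cO_X)=0$. This proves (1).

A finite base change multiplies $N$ by a positive integer. So by semistable reduction we may assume that there is a smooth model $f\colon\cW\to C$, equal to $X\times C^\circ$ over $C^\circ$, with the following properties. The special fibre $\cW_0$ is reduced, and $\cW_0+\cD$ is a simple normal crossing divisor, where $\cD$ is the closure of the given family. Then $\cD\to C$ is semistable.

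After shrinking $C$, let $\omega$ generate the line bundle $f_*\cO(K_{\cW}+\cD+\cW_0)$. For this form
$$\Delta_{\cW}=\cD+\cW_0-G,$$
where $G$ is effective and supported on $\cW_0$. Thus $\omega$ is log canonical, it has no divisor of zeroes over $C^\circ$, and $\cW$ is an snc model. By Corollary~\ref{cor_form} all strata of $\cW$ have dimension at least $c$.

The sheaf $R^1f_*\omega_{\cW}$ is torsion-free by \cite[Theorem~2.1]{Kol}, and its rank is $h^1(X,K_X)=0$. So it vanishes, and the residue map
$$f_*\cO(K_{\cW}+\cD+\cW_0)\to f_*\cO(K_{\cD}+\cD_0)$$
is surjective. The residue of $\omega$ therefore generates the target, and its restriction to $\cD_0$ can be taken as $\Omega$.

Let $Z$ be a component of an intersection of $q+1$ components of $\cD_0$ along which $\Omega$ has a nonzero residue. As a section of $\cO(K_{\cD}+\cD_0)$, the residue of $\omega$ has divisor $G|_{\cD}$. So none of the $q+1$ components of $\cW_0$ through $Z$ appears in $G$. Hence $Z$ is a stratum of $\cW$, and $d-q=\dim Z\geq c$. This gives $q+1\leq n-c$ and $q<d$, which proves (2).
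\end{proof}

\subsection{Examples}
Sections~\ref{sec_pairs}--\ref{sec_cy} use only the properties of $X$ listed in Corollary~\ref{cor_X}. Theorem~\ref{thm_pairs} uses only the contraction. The examples below show the role of each part of Construction~\ref{constr_M}.

\begin{ex}[Picard number three]
The blow-up $\Phi\to Q$ serves only to lower the dimension. Let $M'$ be the bundle with fibre $Q\times\PP^1$ over $\Gr(2,k)$. A point of $M'$ is a line in $\PP^{k-1}$ with a marked point and a divisor of degree four satisfying $I=0$. The computation in Proposition~\ref{prop_fano} gives
$$-K_{M'}=3\xi+2\eta+(k-7)h .$$
For $k=8$ we obtain a Fano manifold of dimension $16$ and Picard number $3$. It contracts onto $(S_1,B_1)$ by the proof of Proposition~\ref{prop_contract}. So Theorem~\ref{thm_pairs} holds for it, with the bound $1$.
\end{ex}

\begin{ex}[The dihedral case]
Replace $Q$ by $\PP(V_3)$. The stabilizer of a general binary cubic is the dihedral group of order $6$, and the base of the contraction becomes the line with cone points of orders $2,2,3$. Its anticanonical degree is $\frac13$, which is exactly enough to raise the coefficient $\frac23$ to $1$. So this orbifold carries a maximal pair, and the proof of Proposition~\ref{prop_key} breaks down. The same happens for all cyclic and dihedral groups, which is why we use the tetrahedral one.
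\end{ex}

We do not know the smallest dimension of a Fano manifold without a large complex structure limit. Our method needs a rational contraction, so it says nothing about manifolds of Picard number one.

\end{document}
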